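# Huber's conjectures on robust regression, and inference for kernel M-estimators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a regression M-estimator with $p$ parameters and an arbitrary design of maximal leverage $h$. Huber conjectured that every linear contrast is asymptotically normal if $hp\to0$, and suggested that $h\to0$ is enough under symmetry.

We prove the first conjecture with no logarithmic loss. The proof covers nonsmooth losses and quadratic penalties. For quantile regression it improves the growth condition from $p^3/n\to0$ (up to logarithms) to $p^2/n\to0$, which we show is sharp even under symmetry. The second conjecture is false as stated. We prove it under $h\log(2p)\to0$ and show that this logarithm is of the right order.

As an application we obtain pointwise normality and simultaneous confidence bands for nonsmooth M-estimators in reproducing kernel Hilbert spaces.

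## 1. Introduction

Kalogridis [14] studies regularized M-estimators in a reproducing kernel Hilbert space (RKHS) with convex, possibly nonsmooth, losses. He proves $L^2$ rates when $\mathcal N_\infty(\lambda)^2/n\to0$, where $\mathcal N_\infty$ is his spectral complexity, and names confidence bands as the next goal. Bands require the distribution of the estimator, and the obstacle to finding it is already present in linear regression. The ratio $\mathcal N_\infty/n$ plays the role of a maximal leverage, and his condition is a version of one that Huber conjectured to be sufficient for normality.

Let $y_i=x_i^\top\beta^*+e_i$, $i\le n$, with a fixed design matrix $X$ of full rank $p$ and i.i.d. errors whose law does not depend on $n$. Let $\hat\beta$ minimize $\sum_i\rho(y_i-x_i^\top\beta)$, where $\rho$ is convex with bounded right derivative $\psi$. Assume $E\psi(e_1)=0$, and put
$$\sigma^2=E\psi(e_1)^2>0,\qquad \gamma=\tfrac{d}{du}E\psi(e_1+u)\big|_{u=0}>0,\qquad h=\max_i x_i^\top(X^\top X)^{-1}x_i .$$
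The question is when
$$T_n=\frac{\gamma}{\sigma}\,\frac{a^\top(\hat\beta-\beta^*)}{\sqrt{a^\top(X^\top X)^{-1}a}}\ \Rightarrow\ N(0,1)\quad\text{for every sequence }a=a_n\ne0.\tag{CLT}$$
For least squares, $h\to0$ suffices. For smooth bounded $\psi$, Huber [13, §7.4] made two conjectures, paraphrased here.

* **(H1)** $hp\to0$ implies (CLT).
* **(H2)** If $\rho$ and the error law are symmetric, then perhaps $h\to0$ implies (CLT).

Always $h\ge p/n$. Call a design *balanced* if $h=O(p/n)$.

### Previous results

*Smooth losses.* Huber [12] proved (CLT) under $hp^2\to0$, and Yohai and Maronna [23] under $hp^{3/2}\to0$. Portnoy [20] reached $(p\log n)^{3/2}/n\to0$ under further conditions on the design. Mammen [18] obtained a stochastic expansion under $hn^{1/3}(\log n)^{2/3}\to0$. This gives (H1) for smooth losses and balanced designs, but it always requires $p=o(n^{2/3})$.

*Nonsmooth losses.* For quantile regression with general regressors, the conditions of Welsh [22] and He and Shao [11] amount to $p^3/n\to0$ up to logarithms; see also [2]. He, Pan, Tan and Zhou [10] reach $p^{8/3}/n\to0$ for a smoothed estimator, and attribute the gain to smoothing. Weaker conditions are known for special designs, notably locally supported bases [4] and the slope in one-way panels [7].

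*Proportional dimension.* Normality results with $p\asymp n$, such as [1, 16], assume random designs or further conditions on the design and the loss. See also [9, 17].

### What is new

| Setting (general designs) | Previous condition | This paper |
|---|---|---|
| Quantile loss, balanced design | $p^3/n\to0$, up to logarithms | $p^2/n\to0$, sharp |
| Smooth $\psi$ | $hp^{3/2}\to0$, or $hp\to0$ together with Mammen's condition | $hp\to0$, also for nonsmooth $\psi$ |
| Smooth $\psi$, symmetry | $hn^{1/3}(\log n)^{2/3}\to0$ | $h\log(2p)\to0$, sharp in order |

The usual method bounds the norm of the linearization remainder. This cannot give the first row, because for quantile regression that norm is typically of order $(p^3/n)^{1/4}$. We control one direction at a time, using the optimal value of a linearly perturbed problem.

The argument draws on convexity methods [19], leave-one-out analysis [9], and Stein's method for concentration [5]. Throughout, $\psi$ is bounded, as in Huber's work. This excludes the expectile loss treated in [14].

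## 2. Main results

The first theorem is non-asymptotic and allows a penalty and non-identically distributed data. Let $x_i\in\mathbb R^d$ be fixed, let the $y_i$ be independent, and let $A\succeq0$. Put
$$L(\beta)=\sum_i\rho(y_i-x_i^\top\beta)+\tfrac12\beta^\top A\beta .$$
Write $\psi_-$ and $\psi_+=\psi$ for the one-sided derivatives of the convex function $\rho$. Let $\beta^*$ solve the population equation
$$\sum_i\Psi_i(0)x_i=A\beta^*,\qquad\text{where } e_i=y_i-x_i^\top\beta^*,\quad \Psi_i(u)=E\psi(e_i+u).$$
Assume the following for some $K\ge2$.

**(C1)** $|\psi|\le K$, and there are $\gamma_i\in[1/K,K]$ with $|\Psi_i(u)-\Psi_i(0)-\gamma_iu|\le Ku^2$ for $|u|\le1/K$.

**(C2)** $\psi$ is the sum of a $K$-Lipschitz function and a step function with at most $K$ jumps. For each jump point $b$, each $e_i$ has a density bounded by $K$ on $J_b=[b-1/K,\,b+1/K]$, and lies on each side of $J_b$ with probability at least $1/K$.

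These conditions cover:

* bounded $\psi$ with bounded Lipschitz derivative, and any error law with $\gamma>0$;
* the quantile loss, if the error density is positive and Lipschitz near $0$;
* Huber's loss, if $\gamma>0$ and the density is bounded near the two corners.

No moments of the errors are needed.

Assume that $H=A+\sum_i\gamma_ix_ix_i^\top$ is invertible, and define
$$h_i=\gamma_ix_i^\top H^{-1}x_i,\qquad h=\max_ih_i,\qquad p=\sum_ih_i,\qquad \zeta_i=\psi(e_i)-\Psi_i(0).$$
In the setting of Section 1, these are the same $h$ and $p$ as before.

**Theorem 1.** There are $c,C>0$, depending only on $K$, with the following property. Let $s\ge1$, $0<\varepsilon\le1$ and $D=p+s^2+\log(1/\varepsilon)$, and suppose $hD\le c\varepsilon^6$. Then for each $a\in\mathbb R^d$, with probability at least $1-3e^{-s^2}$, the function $L$ has a minimizer, and every minimizer $\hat\beta$ satisfies $\|H^{1/2}(\hat\beta-\beta^*)\|^2\le CD$ and
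$$\Big|a^\top(\hat\beta-\beta^*)-\sum_i a^\top H^{-1}x_i\,\zeta_i\Big|\le2\varepsilon s\sqrt{a^\top H^{-1}a}.$$

**Corollary (H1).** In the setting of Section 1, conditions (C1), (C2) and $hp\to0$ imply (CLT), for any measurable choice of minimizer.

*Proof.* Take $\varepsilon=s^{-2}$ with $s$ fixed and arbitrarily large. Theorem 1 gives $T_n=\sum_iv_i\psi(e_i)/\sigma+o_P(1)$, where $\sum_iv_i^2=1$ and $\max_iv_i^2\le h\to0$. Apply Lindeberg's theorem. ∎

**Theorem 2 (H2, corrected).** In the setting of Section 1, let $\rho$ and the error law be symmetric. Assume one of the following.

* **(a)** $\psi'$ is bounded and Lipschitz. The error law is otherwise arbitrary.
* **(b)** $\psi(u)=\max(-k,\min(k,u))$, and the errors have a density that is bounded away from zero on a neighbourhood of $[-k,k]$.

If $h\log(2p)\to0$, then $\hat\beta$ is unique with probability tending to one, and (CLT) holds.

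For balanced designs this allows $p=o(n/\log n)$.

**Theorem 3 (sharpness).**

* **(i)** Let $\rho(u)=|u|$, with errors uniform on $[-1,1]$. For every $\kappa>0$ there are balanced designs with $hp\to\kappa$ and $p^2/n\to\kappa$, and contrasts, such that
$$T_n\Rightarrow\tfrac12N(\sqrt\kappa,1)+\tfrac12N(-\sqrt\kappa,1).$$
* **(ii)** Let $\psi=\tanh$. Consider any sequence of one-way layouts with $p_m$ groups of size $m\to\infty$, so that $h=1/m\to0$. If $h\log p_m\to\infty$, there are a symmetric error law and contrasts for which $T_n$ is not tight.

The limit in (i) is not Gaussian, so no correction of bias or variance can repair it. The kernel results are stated as Theorem 4 in Section 6.

### Standard tools

Let $\chi_i$ be independent uniform signs. Matrix norms are operator norms.

**(F1)** Symmetrization and contraction [15, Lemma 6.3, Theorem 4.12]. Let $\phi_i$ be independent random $K$-Lipschitz functions with $\phi_i(0)=0$, and let $\Phi\ge0$ be convex and nondecreasing. Then
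$$E\Phi\Big(\sup_{\|\theta\|\le r}\Big|\sum_i(\phi_i-E\phi_i)(x_i^\top\theta)\Big|\Big)\le E\Phi\Big(4Kr\Big\|\sum_i\chi_ix_i\Big\|\Big).$$

**(F2)** [15, Theorem 4.7]. For fixed vectors $z_i$ and $t>0$,
$$P\Big(\Big\|\sum_i\chi_iz_i\Big\|>2\Big(\sum_i\|z_i\|^2\Big)^{1/2}+t\Big)\le4\exp\Big(-\frac{t^2}{8\|\sum_iz_iz_i^\top\|}\Big).$$

**(F3)** [3, Chapters 3 and 5]. Suppose that, at every point of $\{\pm1\}^n$, the squared changes of $f$ under the $n$ single sign flips sum to at most $v$. Then $\operatorname{Var}f\le v$ and $P(|f-Ef|\ge t)\le2e^{-t^2/(2v)}$. The same tail bound holds for a $\sqrt v$-Lipschitz function $f$ of a standard Gaussian vector, and then $\operatorname{Var}f\le E\|\nabla f\|^2$.

**(F4)** Matrix Bernstein inequality [21]. If $\sum_ix_ix_i^\top=I_p$, $\|x_i\|^2\le h$, and the $B_i\in[0,K]$ are i.i.d., then for $0<\eta\le1$,
$$P\Big(\Big\|\sum_iB_ix_ix_i^\top-(EB_1)I\Big\|>\eta\Big)\le2p\,e^{-c_K\eta^2/h}.$$

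## 3. Proof of Theorem 1

### 3.1 A family of perturbed problems

After a linear change of coordinates, $H=I$ and $\|a\|=1$. Put $v_i=a^\top x_i$. Then
$$\sum_i(x_i^\top\theta)^2\le K\|\theta\|^2,\qquad \|x_i\|^2\le Kh,\qquad\sum_i\|x_i\|^2\le Kp,\qquad \sum_iv_i^2\le K.$$

In this section $C$ and $c_0$ depend only on $K$, and $C$ may change from line to line. We fix three further constants, in this order: a large $M$, a large $C_1$, and the small $c$ of the theorem. Set
$$r^2=C_1D,\qquad\delta=r\sqrt{Kh},\qquad \ell=2/\varepsilon^2 .$$
The hypothesis gives $\delta\le(C_1Kc)^{1/2}\varepsilon^3$. So the choice of $c$ makes $\delta/\varepsilon^3$ as small as we wish. In particular, we may assume $\delta\le1/(2K^2)$ and $\ell\delta\le1$.

By the population equation,
$$F(\theta):=L(\beta^*+\theta)-L(\beta^*)=\sum_i\big\{\rho(e_i-x_i^\top\theta)-\rho(e_i)+\Psi_i(0)x_i^\top\theta\big\}+\tfrac12\theta^\top A\theta .$$
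For $g\in\mathbb R^d$ define
$$V(g)=\max_{\|\theta\|\le r}\{g^\top\theta-F(\theta)\},$$
and let $\theta(g)$ be the maximizer of least norm. It is the limit, as $\eta\downarrow0$, of the unique maximizers obtained by adding $\eta\|\theta\|^2$ to $F$. In particular it is jointly measurable in $g$ and the data.

Put $S=\sum_i\zeta_ix_i$ and
$$u_i(g)=x_i^\top\theta(g),\qquad R(g)=a^\top(\theta(g)-g-S),$$
$$\xi_i(g)=\psi_\pm(e_i-u_i(g))-\psi(e_i)+\gamma_iu_i(g).$$
In the last line we use $\psi_+$ if $v_i\ge0$ and $\psi_-$ otherwise. Note that $|u_i(g)|\le\delta$.

**Lemma 1.** There is a random variable $N\ge0$ with $EN\le Ce^{-c_0r^2}$ such that
$$R(g)\le\sum_iv_i\xi_i(g)+N\qquad\text{whenever }\|g\|\le r/8 .$$
If $N<r/8$, the global minimizers of $F$ exist and are exactly its minimizers over $\|\theta\|\le r$.

*Proof.* Let $\mathcal E=\sup_{\|\theta\|\le r}|F(\theta)-EF(\theta)|$ and $N=(\mathcal E/r-r/8)_+$. By (F1) and (F2), for $C_1$ large,
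$$EN\le E\Big(4K\Big\|\sum_i\chi_ix_i\Big\|-r/8\Big)_+\le Ce^{-c_0r^2}.$$
Integrating (C1) gives, for $\|\theta\|\le r$,
$$EF(\theta)\ge\tfrac12\|\theta\|^2-\tfrac K3\sum_i|x_i^\top\theta|^3\ge\tfrac14\|\theta\|^2 .$$
Hence $F\ge r^2/8-rN$ on the sphere $\|\theta\|=r$. Since $F$ is convex and $F(0)=0$, the last assertion follows.

At $\theta=\theta(g)$, optimality gives $g-\mu\theta\in\partial F(\theta)$ for some $\mu\ge0$, with $\mu=0$ unless $\|\theta\|=r$. If $\|\theta\|=r$, then
$$0=F(0)\ge F(\theta)-g^\top\theta+\mu r^2\ge-rN+\mu r^2 .$$
So $\|\mu\theta\|\le N$ in all cases. Since $A\theta=\theta-\sum_i\gamma_iu_ix_i$, the optimality condition reads
$$\theta-g-S=\sum_i\big(\psi_i^*-\psi(e_i)+\gamma_iu_i\big)x_i-\mu\theta$$
for some $\psi_i^*\in[\psi_-(e_i-u_i),\psi_+(e_i-u_i)]$. Take the inner product with $a$. ∎

### 3.2 The effect of one observation

Write $e_i$ as its quantile function applied to $U_i$, where the $U_i$ are independent and uniform on $(0,1)$. From now on, $\chi_i=\operatorname{sign}(U_i-\frac12)$. Let $E_i$ and $P_i$ integrate over $U_i$ only. A superscript $i$ means that $U_i$ is set equal to $\frac12$.

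**Lemma 2.** Fix $g$. The fitted value $u_i=u_i(g)$ is nondecreasing in $U_i$, and $(u_i^i)^2\le2E_iu_i^2$. Moreover, with $\xi_i=\xi_i(g)$,
$$|E_i\xi_i|\le C\,E_i(\chi_iu_i)+C\,E_iu_i^2,\tag{1}$$
$$E_i|\xi_if|\le C\,E_i(u_i^2+f^2)\quad\text{for every bounded nondecreasing function }f\text{ of }U_i.\tag{2}$$

*Proof.* It suffices to prove monotonicity after adding $\eta\|\theta\|^2$ to $F$. Suppose two values $e<e'$ of $e_i$ gave fitted values $u>u'$. Adding the two strict optimality inequalities gives
$$\rho(e-u)+\rho(e'-u')<\rho(e-u')+\rho(e'-u).$$
The arguments on the right lie between those on the left and have the same sum. This contradicts convexity.

By monotonicity, $|u_i|\ge|u_i^i|$ on one half of $(0,1)$, so $(u_i^i)^2\le2E_iu_i^2$.

By (C2), $e_i\in J_b$ implies $U_i\in[1/K,1-1/K]$ almost surely. On that interval every nondecreasing $f$ satisfies
$$|f(U_i)|\le K\,E_i|f|.\tag{3}$$

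Let $w\in[-\delta,\delta]$ not depend on $U_i$. Let $B_b(w)$ be the event that $e_i-b$ lies in the closed interval between $u_i$ and $w$. Then
$$|\psi_\pm(e_i-u_i)-\psi(e_i-w)|\le K|u_i-w|+2K\sum_b\mathbf 1_{B_b(w)} .\tag{4}$$
On $B_b(w)$ we have $e_i\in J_b$, so (3) gives $|e_i-b-w|\le|u_i-w|\le KE_i|u_i-w|$. The density bound now yields
$$P_i(B_b(w))\le2K^2E_i|u_i-w|.\tag{5}$$

For (1), take $w=u_i^i$. Monotonicity gives the identity
$$E_i|u_i-w|=E_i\big(\chi_i(u_i-w)\big)=E_i(\chi_iu_i).$$
By (4) and (5), $E_i\xi_i$ differs from $\Psi_i(-w)-\Psi_i(0)+\gamma_iw$ by at most $CE_i(\chi_iu_i)$. That expression is at most $Kw^2\le2KE_iu_i^2$ in absolute value.

For (2), take $w=0$. Then (3), (4) and (5) give
$$E_i|\xi_if|\le2KE_i|u_if|+C\,E_i|u_i|\,E_i|f|\le C\,E_i(u_i^2+f^2).\qquad∎$$

### 3.3 Concentration of the optimal value

For $z\ge1$, let $\mathcal P(z)$ be the statement
$$P\big(|a'^\top\theta(g)|>Mz\big)\le4e^{-z^2}\qquad\text{for all unit vectors }a'\text{ and all }\|g\|\le z .$$
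It is trivially true for $z\ge r/M$, because $\|\theta(g)\|\le r$.

**Lemma 3.** Let $1\le z\le r/M$, and suppose $\mathcal P(z')$ holds for all $z'\ge2z$. Let $t=\varepsilon z$, $\|g\|\le z$ and $\|a\|=1$. Then
$$Z:=V(g+ta)-V(g)-t\,a^\top(g+S)-t^2/2$$
satisfies $P(Z\ge t^2)\le e^{-z^2}$.

*Proof.* Put $g_\tau=g+\tau a$ for $0\le\tau\le t$. With $M\ge16$ we have $\|g_\tau\|\le2z\le r/8$. Since $a^\top\theta(g_\tau)$ is a subgradient of the convex function $\tau\mapsto V(g_\tau)$,
$$Z=\int_0^tR(g_\tau)\,d\tau .\tag{6}$$

*Step 1: change of measure.* Suppose that $P(Z\ge t^2)>e^{-z^2}$. Define a probability measure $Q$ by
$$\frac{dQ}{dP}=\Lambda=\frac{e^{\ell\min(Z,t^2)}}{m},\qquad m=Ee^{\ell\min(Z,t^2)} .$$
Since $\ell t^2=2z^2$, we have $m\ge e^{z^2}$ and $\Lambda\le e^{z^2}$. Jensen's inequality gives $E\Lambda\log\Lambda\ge0$, and therefore
$$E_QZ\ge\ell^{-1}\log m\ge t^2/2.\tag{7}$$
We will contradict (7) by showing that $E_QR(g_\tau)\le t/4$ for every $\tau$.

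Integrating tails and using $\Lambda\le e^{z^2}$ gives the following implication for any $Y\ge0$ and $B>0$:
$$P(Y>Bz')\le4e^{-z'^2}\ \text{ for all }z'\ge2z\quad\Longrightarrow\quad E_QY^2\le5B^2z^2 .\tag{8}$$

*Step 2: the density depends weakly on each observation.* Setting $U_i=\frac12$ changes $F(\theta)$ by at most $2K|x_i^\top\theta|$. Evaluating each objective at the maximizer of the other gives
$$|V(g')-V^i(g')|\le2K\big(|u_i(g')|+|u_i^i(g')|\big)\qquad\text{for every }g'.$$
Hence $|Z-Z^i|\le2KY_i$, where
$$Y_i=|u_i(g_0)|+|u_i^i(g_0)|+|u_i(g_t)|+|u_i^i(g_t)|+t|v_i|\le5\delta .$$
Because $\ell\delta\le1$, it follows that
$$\Lambda^i\le C\Lambda,\qquad|\Lambda-\Lambda^i|\le C\ell\,Y_i\Lambda^i .\tag{9}$$

*Step 3: the mean of the remainder under $Q$.* Fix $\tau$, and write $u_i=u_i(g_\tau)$, $\xi_i=\xi_i(g_\tau)$ and
$$W_i=u_i(g_0)^2+u_i(g_\tau)^2+u_i(g_t)^2+t^2v_i^2 .$$
Each of the five terms of $Y_i$ is the absolute value of a nondecreasing, possibly constant, function of $U_i$ with mean square at most $2E_iW_i$. So (2) and Cauchy–Schwarz give
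$$E_i\big[Y_i(|\xi_i|+|u_i|)\big]\le CE_iW_i .$$
Recall that $\Lambda^i$ does not depend on $U_i$. Using (9), then (1), then (9) again,
$$\begin{aligned}|E\Lambda\xi_i|&\le E\big[\Lambda^i|E_i\xi_i|\big]+C\ell\,E\Lambda^iW_i\\&\le C'E\Lambda^i\chi_iu_i+C\ell\,E\Lambda^iW_i\\&\le C'E\Lambda\chi_iu_i+C\ell\,E\Lambda W_i .\end{aligned}$$
Here $C'$ is the constant in (1), which is the same for all $i$. By Lemma 1,
$$E_QR(g_\tau)\le C'E_Q\sum_i|v_i|\chi_iu_i+C\ell\,E_Q\sum_i|v_i|W_i+e^{z^2}EN.\tag{10}$$

*Step 4: the three terms in (10).* The first sum equals $\theta(g_\tau)^\top\sum_i|v_i|\chi_ix_i$, so it is at most $r\|\sum_i|v_i|\chi_ix_i\|$. We have $\sum_iv_i^2\|x_i\|^2\le K^2h$. By (F2) and (8), the $Q$-mean of this sum is at most $Cr\sqrt h\,z\le C\delta z$.

For the second term, let $g'\in\{g_0,g_\tau,g_t\}$. The hypothesis, applied in the direction of $x_i$, and (8) give $E_Qu_i(g')^2\le5KhM^2z^2$. By Cauchy–Schwarz and $\sum_iu_i(g')^2\le Kr^2$,
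$$E_Q\sum_i|v_i|u_i(g')^2\le\sqrt K\,r\Big(\sum_iv_i^2E_Qu_i(g')^2\Big)^{1/2}\le CM\delta z .$$
Also $t^2\sum_i|v_i|^3\le K\delta z$, because $t\le z\le r$.

For the third term, $z\le r/M$ gives $e^{z^2}EN\le Ce^{-c_0r^2/2}$ once $M^2\ge2/c_0$. Altogether,
$$E_QR(g_\tau)\le CM\varepsilon^{-2}\delta z+Ce^{-c_0r^2/2}.$$
The last term is at most $\varepsilon/8$ for $C_1$ large. The first term is at most $\varepsilon z/8$ for $c$ small. Thus $E_QR(g_\tau)\le t/4$. By (6), $E_QZ\le t^2/4$, which contradicts (7). ∎

### 3.4 Conclusion

Every maximizer $\theta$ in $V(g)$ satisfies $V(g+ta)\ge V(g)+t\,a^\top\theta$. So on $\{Z<t^2\}$ it satisfies $a^\top(\theta-g-S)<3t/2$. Apply this to $a$ and to $-a$. Under the hypotheses of Lemma 3, with probability at least $1-2e^{-z^2}$,
$$|a^\top(\theta-g-S)|\le2\varepsilon z\qquad\text{for every maximizer }\theta\text{ in }V(g).\tag{11}$$

Hoeffding's inequality gives $P(|a^\top S|>\sqrt{2K^3}\,z)\le2e^{-z^2}$. If $M\ge3+\sqrt{2K^3}$, this and (11) imply $\mathcal P(z)$.

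So if $\mathcal P$ holds on $[z_0,\infty)$, it holds on $[\max(1,z_0/2),\infty)$. Starting from $z_0=r/M$, we obtain $\mathcal P(z)$ for all $z\ge1$. Hence (11) holds, with the stated probability, for all $1\le z\le r/M$.

Take $g=0$ and $z=s$, which is allowed when $C_1\ge M^2$. For $C_1$ large, Markov's inequality gives $P(N\ge r/8)\le e^{-s^2}$. Outside this event, Lemma 1 identifies the maximizers in $V(0)$ with the vectors $\hat\beta-\beta^*$. They have norm at most $r$, and (11) is the required bound. ∎

## 4. Proof of Theorem 2

Normalize so that $X^\top X=I$, $\beta^*=0$ and $\|a\|=1$. Then $h_i=\|x_i\|^2$. Constants may depend on $\psi$ and the error law, but not on the small parameter $\eta$ below. By Lindeberg's theorem it suffices to prove
$$\gamma a^\top\hat\beta-a^\top X^\top\psi(e)\to0\quad\text{in probability}.\tag{12}$$

We will use the following union bound. If $P(|u_j|\ge\eta)\le2e^{-c\eta^2/h_j}$ for all $j$, then $e^{-x}\le1/x$ and $\sum_jh_j=p$ give
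$$P(\|u\|_\infty\ge\eta)\le C\eta^{-2}p\,e^{-c\eta^2/(2h)}\to0.\tag{13}$$

### Case (a)

Fix a small $\eta>0$, and take $n$ so large that $\sqrt h\le\eta$. Write $e_i=\chi_i|e_i|$ with independent uniform signs, and condition on the magnitudes $|e_i|$.

Since $\psi'$ is even, the matrix $J=\sum_i\psi'(e_i)x_ix_i^\top$ is now fixed. By (F4) we may assume $\|J-\gamma I\|\le\eta$. Then $\Pi=XJ^{-1}X^\top$ has norm at most $C$, and its $i$th row and column have norm at most $C\sqrt{h_i}$.

Choose an odd function $\pi$ that equals the identity on $[-\eta,\eta]$ and satisfies $|\pi|\le2\eta$, $|\pi'|\le1$ and $|\pi''|\le C/\eta$. Put
$$q_i(u)=\psi(e_i-\pi(u))-\psi(e_i)+\psi'(e_i)\pi(u).$$
Then $|q_i|\le C\eta^2$, $|q_i'|\le C\eta$, and $q_i'$ is $C$-Lipschitz. By the contraction mapping theorem, the equation
$$u=\Pi\big(\psi(e)+q(u)\big),\qquad q(u)=(q_i(u_i))_{i\le n},$$
has a unique solution $u\in\mathbb R^n$. By uniqueness, $u$ and $q(u)$ are odd functions of the sign vector, so they have mean zero.

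Let $\Delta_{ji}$ be the change in $u_j$ when $\chi_i$ is flipped. Let $W_{ji}=q_j(u_j+\Delta_{ji})-q_j(u_j)$, with $q_j$ taken before the flip. The flip also changes the function $q_i$ itself. So the matrix of changes of $q(u)$ is $D_1+W$, where $D_1$ is diagonal with $\|D_1\|\le C\eta^2$. Therefore
$$\Delta=\Pi(D_0+W),\qquad D_0=D_1-2\operatorname{diag}(\psi(e_i)).\tag{14}$$

Since $|W_{ji}|\le C\eta|\Delta_{ji}|$ and $\eta$ is small, (14) shows that every column of $\Delta$ has norm at most $C\sqrt h$. Next, Taylor's formula gives
$$W=\operatorname{diag}(q_j'(u_j))\,\Delta+W',\qquad|W'_{ji}|\le C\Delta_{ji}^2 .$$
The absolute column sums of $W'$ are at most $Ch$, and its absolute row sums are at most $C\|\Delta\|^2$. Schur's test gives $\|W'\|\le C\sqrt h\,\|\Delta\|$. Hence $\|W\|\le C\eta\|\Delta\|$. Substituting in (14), we obtain, for every sign vector,
$$\|\Delta\|\le C,\qquad\|D_0+W\|\le C,\qquad\|D_1+W\|\le C\eta .\tag{15}$$

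By (14) and (15), the $j$th row of $\Delta$ has norm at most $C\sqrt{h_j}$. So (F3) and (13) give $\|u\|_\infty<\eta$ with probability tending to one.

Put $\theta=J^{-1}X^\top(\psi(e)+q(u))$, so that $X\theta=u$. When $\|u\|_\infty<\eta$,
$$X^\top\psi(e-X\theta)=X^\top(\psi(e)+q(u))-J\theta=0 .$$
The Hessian of the objective at $\theta$ is at least $J-C\eta I\succ0$. So $\theta$ is then the unique minimizer. Finally,
$$\gamma a^\top\theta-a^\top X^\top\psi(e)=\gamma(XJ^{-1}a)^\top q(u)+a^\top(\gamma J^{-1}-I)X^\top\psi(e).$$
Both terms have conditional mean zero and conditional variance at most $C\eta^2$. For the first term this follows from (F3) and (15), and for the second from independence of the signs. Since $\eta$ is arbitrary, (12) follows.

### Case (b)

Choose $0<\eta_0\le k/2$ and $c_1>0$ such that the density is at least $c_1$ on $I_0=[-k-\eta_0,k+\eta_0]$. Write the error law as a mixture of two symmetric laws. The first is uniform on $[-k/2,k/2]$ and has weight $\alpha=c_1k/2$. The second then has density at least $c_1/2$ on $I_0$.

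Let $B_i$ indicate that $e_i$ comes from the first component, and condition on the $B_i$. By (F4) we may assume $\sum_iB_ix_ix_i^\top\succeq(\alpha/2)I$.

Generate $e_i$ from a standard Gaussian $G_i$ by the quantile transform of its component, and let $\bar e_i$ be $e_i$ clipped to $I_0$. Then $\bar e_i$ is an odd $C$-Lipschitz function of $G_i$. Let $\theta$ minimize
$$\sum_i\Big\{\rho(\bar e_i-x_i^\top\theta)+\tfrac12\big(|x_i^\top\theta|-\eta_0\big)_+^2\Big\}.$$
Each term with $B_i=1$ is $1$-strongly convex in $x_i^\top\theta$. So the objective is $(\alpha/2)$-strongly convex. Its gradient is $1$-Lipschitz in $\bar e$. Hence $\theta$ is an odd $C$-Lipschitz function of $G$, and so is
$$R=\gamma a^\top\theta-a^\top X^\top\psi(\bar e).$$

Fix a small $\eta<\eta_0$. By (F3) and (13), $\|X\theta\|_\infty<\eta$ with probability tending to one. On this event the modified and original objectives have the same gradient near $\theta$, so $\theta$ is the unique minimizer $\hat\beta$. Also $\psi(\bar e)=\psi(e)$.

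Let $D^\pm=\operatorname{diag}(\mathbf 1\{|e_i|\le k\pm\eta\})$. On the same event, consider a sufficiently small change $\Delta\bar e$. It changes $\psi(\bar e-X\theta)$ by $D(\Delta\bar e-X\Delta\theta)$ and $\psi(\bar e)$ by $D'\Delta\bar e$, for some diagonal matrices $D,D'$ between $D^-$ and $D^+$.

Put $\omega=P(k-\eta<|e_1|\le k+\eta)$. By (F4), with probability tending to one, both matrices $X^\top D^\pm X$ are within $2\omega$ of $\gamma I$. The estimating equation then gives $\Delta\theta=(X^\top DX)^{-1}X^\top D\Delta\bar e$, and so
$$\frac{|\Delta R|}{\|\Delta\bar e\|}\le\|\gamma(X^\top DX)^{-1}-I\|+\|X^\top(D^+-D^-)X\|^{1/2}\le C\sqrt\omega .$$
Since $\omega\to0$ as $\eta\to0$, the bounded quantity $\|\nabla_GR\|$ tends to zero in probability. The conditional mean of $R$ is zero, so the Gaussian Poincaré inequality in (F3) gives $R\to0$ in probability. This is (12). ∎

## 5. Proof of Theorem 3

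Take $\beta^*=0$ and $a=(1,\dots,1)^\top$.

**(i)** Here $\gamma=\sigma=1$. Use a one-way layout with $p$ groups of even size $m$, where $p/m\to\kappa$. Add one observation with regressor $x_0=a/(mp)$ and error $e_0$. Then $n=mp+1$ and $p/n\le h\le1/m$. So $hp\to\kappa$ and $p^2/n\to\kappa$. Also $a^\top(X^\top X)^{-1}a\sim p/m$.

The loss of group $j$ is constant between its two middle order statistics $\beta_j^-<\beta_j^+$. Outside that interval its slope is at least $2$ in absolute value.

If $e_0>1/m$, the loss of the extra observation equals $e_0-\sum_j\beta_j/(mp)$ on $[-1,1]^p$. So $(\beta_j^+)_j$ is a strict local minimizer, and hence the unique minimizer. If $e_0<-1/m$, the minimizer is $(\beta_j^-)_j$. Thus a single observation breaks all $p$ ties in the same direction.

The variable $(1+\beta_j^+)/2$ has the Beta$(m/2+1,m/2)$ law. So $\beta_j^+$ has mean $1/(m+1)$, variance $m/(m+1)^2$, and fourth central moment $O(m^{-2})$. Lyapunov's theorem and symmetry give
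$$\sqrt{m/p}\,\sum_j\beta_j^\pm\Rightarrow N(\pm\sqrt\kappa,1).$$
The error $e_0$ is independent of these sums, and each of the two cases has probability tending to $\frac12$. This proves (i).

**(ii)** The hypothesis says that $p_m^{-1/(2m)}\to0$. So there is a symmetric law with $P(e_1>p_m)\ge p_m^{-1/(2m)}$ for all large $m$. Write $p=p_m$.

If all errors in group $j$ exceed $p$, then $\hat\beta_j>p$. This has probability at least $p^{-1/2}$, so $P(\max_j\hat\beta_j>p)\to1$. The $\hat\beta_j$ are independent and symmetric. Lévy's inequality gives
$$P\Big(\Big|\sum_j\hat\beta_j\Big|>p\Big)\ge\tfrac12P\Big(\max_j|\hat\beta_j|>p\Big)\to\tfrac12 .$$
Hence $T_n=(\gamma/\sigma)\sqrt{m/p}\sum_j\hat\beta_j$ is not tight. ∎

## 6. Kernel M-estimators

We return to the model of [14]. Let $\mathcal H$ be the RKHS of a continuous kernel $k$ on a compact set $\mathcal X\subset\mathbb R^d$, with $k(x,x)>0$, and write $k_x=k(x,\cdot)$. We observe $y_i=f_0(X_i)+\epsilon_i$, with i.i.d. design points and i.i.d. errors independent of them. For $0<\lambda=\lambda_n\le1$, let
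$$\hat f=\arg\min_{f\in\mathcal H}\ \frac1n\sum_i\rho(y_i-f(X_i))+\lambda\|f\|_{\mathcal H}^2 .$$

Assume that $\psi$ is bounded and that (C2) holds for the $\epsilon_i$. Assume also that $\Psi(u)=E\psi(\epsilon_1+u)$ has a Lipschitz derivative near $0$, with $\Psi(0)=0$, $\gamma=\Psi'(0)>0$ and $\sigma^2=E\psi(\epsilon_1)^2>0$.

Put $\Sigma=E\,k_{X_1}\otimes k_{X_1}$ and $K_\lambda(x)=\langle k_x,(\Sigma+\lambda)^{-1}k_x\rangle$. The spectral complexity of [14] is $\mathcal N_\infty=\sup_xK_\lambda(x)$. The effective dimension is $\mathcal N=EK_\lambda(X_1)\le\mathcal N_\infty$.

Let $f^*$ minimize the expected objective given the design,
$$\bar L(f)=\frac1n\sum_i\int_0^{f_0(X_i)-f(X_i)}\Psi(u)\,du+\lambda\|f\|_{\mathcal H}^2 .$$
Thus $f^*-f_0$ is the smoothing bias. Put $b_i=f_0(X_i)-f^*(X_i)$ and $B=\max_i|b_i|$. With $H_0=2n\lambda I+\gamma\sum_ik_{X_i}\otimes k_{X_i}$, define
$$w_i(x)=\langle k_x,H_0^{-1}k_{X_i}\rangle,\qquad\tau(x)^2=\langle k_x,H_0^{-1}k_x\rangle,$$
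$$\mathcal R(x)=\tau(x)^{-1}\Big|\hat f(x)-f^*(x)-\sum_iw_i(x)\psi(\epsilon_i)\Big| .$$
The sum in the last line is the noise term of kernel ridge regression applied to the pseudo-data $f_0(X_i)+\psi(\epsilon_i)/\gamma$. Cox [8] used this comparison for smoothing splines with smooth $\psi$.

**Theorem 4.**

**(a)** If $\mathcal N\mathcal N_\infty/n\to0$ and $B=o_P(1)$, then $\mathcal R(x)=o_P(1)$ for every $x$. Both conditions follow from the hypotheses of [14, Theorem 1].

**(b)** Suppose that $k$ is Hölder continuous, $\log(1/\lambda)=O(\log n)$, $\mathcal N\mathcal N_\infty(\log n)^7/n\to0$, and $B(\log n)^2=o_P(1)$. Then
$$\sup_x\mathcal R(x)=o_P\big((\log n)^{-1/2}\big).$$

**(c)** Suppose also that, for some $c>0$, $\|w(x)\|\ge c\,\tau(x)$ for all $x$ with probability tending to one. Under the conditions of (a),
$$\frac{\hat f(x)-f^*(x)}{\sigma\|w(x)\|}\Rightarrow N(0,1).$$
Under the conditions of (b), let $q$ be the $(1-\alpha)$-quantile, given the design, of $\sup_x|\sum_iw_i(x)G_i|/\|w(x)\|$, with independent standard Gaussian $G_i$. Then
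$$P\big(|\hat f(x)-f^*(x)|\le q\,\sigma\|w(x)\|\ \text{ for all }x\big)\to1-\alpha .$$
The same holds with $f_0$ in place of $f^*$ if $\sup_x|f^*(x)-f_0(x)|/\|w(x)\|=o_P((\log n)^{-1/2})$.

The band treats the scalars $\gamma$ and $\sigma$ as known.

*Proof.* Let $\Sigma_n=n^{-1}\sum_ik_{X_i}\otimes k_{X_i}$. By independence,
$$E\big\|(\Sigma+\lambda)^{-1/2}(\Sigma_n-\Sigma)(\Sigma+\lambda)^{-1/2}\big\|_{HS}^2\le EK_\lambda(X_1)^2/n\le\mathcal N\mathcal N_\infty/n\to0 .$$
So, with probability tending to one,
$$H_0\asymp n(\Sigma_n+\lambda)\asymp n(\Sigma+\lambda)\quad\text{in the operator order}.\tag{16}$$

Condition on the design. Both $\hat f$ and $f^*$ lie in the span of the $k_{X_i}$. Apply Theorem 1 in that space, with
$$A=2n\lambda I,\qquad\beta^*=f^*,\qquad e_i=\epsilon_i+b_i,\qquad\gamma_i=\Psi'(b_i),$$
and with $a$ equal to the projection of $k_x$ onto the span. For small $B$, (C1) and (C2) hold with a fixed $K$, and $(1-CB)H_0\preceq H\preceq(1+CB)H_0$. The span is invariant under $H_0$, so $a^\top H^{-1}a\le C\tau(x)^2$. By (16), $h\le C\mathcal N_\infty/n$ and $p=O_P(\mathcal N)$. Also $\mathcal N$ is bounded away from zero, since $\lambda\le1$.

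The linear term in Theorem 1 is $\sum_iw_i'(x)\{\psi(\epsilon_i+b_i)-\Psi(b_i)\}$, where $w_i'$ is defined with $H$ in place of $H_0$. The operator bounds give
$$\|w(x)\|\le C\tau(x),\qquad\|w'(x)-w(x)\|\le CB\tau(x),\qquad|w_i(x)|+|w_i'(x)|\le C\sqrt h\,\tau(x).$$
Since $\psi$ is bounded and monotone, $E\{\psi(\epsilon_i+b_i)-\psi(\epsilon_i)\}^2\le C|\Psi(b_i)|\le CB$.

So the two linear terms differ by a sum of independent centred variables with total variance at most $CB\tau(x)^2$, each bounded by $C\sqrt h\,\tau(x)$. Whenever $hD\le c\varepsilon^6$, Theorem 1 and Bernstein's inequality give
$$P\Big(\mathcal R(x)>C\big(\varepsilon s+s\sqrt B+s^2\sqrt h\big)\ \Big|\ X_1,\dots,X_n\Big)\le5e^{-s^2}.\tag{17}$$

*Part (a).* Take $\varepsilon=s^{-2}$ in (17), with $s$ fixed and arbitrarily large. This proves the first assertion.

The hypotheses of [14, Theorem 1] include $\mathcal N_\infty^2/n\to0$ and $\lambda^\beta\mathcal N_\infty\to0$, where $\beta$ is the exponent in its source condition. By [14, Lemma 1] they provide $f_\lambda\in\mathcal H$ with
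$$\|f_\lambda-f_0\|_{L^\infty}\to0,\qquad\|f_\lambda-f_0\|_{L^2}^2+\lambda\|f_\lambda\|_{\mathcal H}^2=O(\lambda^\beta).$$
Choose $c_2>0$ with $\int_0^u\Psi\asymp u^2$ for $|u|\le c_2$. On the segment from $f_\lambda$ to $f^*$, convexity gives $\bar L(f)\le\bar L(f_\lambda)=O_P(\lambda^\beta)$. As long as $\max_i|f(X_i)-f_0(X_i)|\le c_2$, this and (16) imply
$$\|f-f_\lambda\|_\infty^2\le C\mathcal N_\infty\langle f-f_\lambda,(\Sigma_n+\lambda)(f-f_\lambda)\rangle\le C\mathcal N_\infty\bar L(f_\lambda)=o_P(1).$$
By continuity, this bound persists along the whole segment with probability tending to one. Hence $B=o_P(1)$.

*Part (b).* The unit vectors $a_x=H_0^{-1/2}k_x/\tau(x)$ satisfy $\|a_x-a_{x'}\|\le C\lambda^{-1/2}\|k_x-k_{x'}\|$. So they have a $1/n$-net of size $n^{O(1)}$.

Apply (17) on this net, with $s^2$ a large multiple of $\log n$ and $\varepsilon=\eta/\log n$, where $\eta>0$ is fixed and arbitrarily small. The condition $hD\le c\varepsilon^6$ holds with probability tending to one. A union bound shows that the maximum of $\mathcal R$ over the net is $o_P((\log n)^{-1/2})$.

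Moreover $\mathcal R(x)=|\langle a_x,\Xi\rangle|$, where
$$\Xi=H_0^{1/2}(\hat f-f^*)-H_0^{-1/2}\sum_i\psi(\epsilon_i)k_{X_i}.$$
The norm bound in Theorem 1 and the boundedness of $\psi$ give $\|\Xi\|=O_P(\sqrt n)$. So passing from the net to all of $\mathcal X$ costs $O_P(n^{-1/2})$.

*Part (c).* The unit vectors $w(x)/\|w(x)\|$ have entries of size $O(\sqrt h)$. The pointwise statement follows from (a) and Lindeberg's theorem.

For the band we use two results of [6] (Proposition 2.1 and Lemma A.1). Consider $n^{O(1)}$ sums of $n$ independent centred terms, each sum having variance one and terms bounded by $C\sqrt h$.

* Their maximum absolute value is within Kolmogorov distance $C(h\log^7n)^{1/6}$ of its Gaussian analogue.
* The Gaussian maximum lies in any interval of length $t$ with probability at most $Ct\sqrt{\log n}$.

Apply these to the sums $\sum_iw_i(x)\psi(\epsilon_i)/(\sigma\|w(x)\|)$ on the net. The vector $w(x)/\tau(x)$ is a bounded linear image of $a_x$ and has norm at least $c$. So discretization changes both suprema by $O_P(n^{-1/2})$. By the second result, this error and the remainder in (b) do not affect the limiting coverage. Neither does a bias of the stated size. ∎

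**Remark.** The variance condition in (c) holds if $\lambda\to0$ and $K_\lambda(x)\asymp\lambda^{-\nu}$ uniformly in $x$ and $\lambda\le1$, for some $\nu<1$. Indeed, $\phi(\lambda)=\lambda\tau(x)^2$ is concave in $\lambda$, with derivative $\gamma\|w(x)\|^2$. By (16), $\phi(M\lambda)\ge2\phi(\lambda)$ for a large fixed $M$. Concavity then gives $\gamma\|w(x)\|^2\ge\tau(x)^2/M$.

This covers Sobolev kernels of order $m>d/2$ on a cube, with a design density bounded above and below. There $\nu=d/(2m)$. The upper bound on $K_\lambda$ is in [14], and the lower bound follows by testing with a bump of width $\lambda^{1/(2m)}$.
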